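\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\boldsymbol\xi}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\be}{\mathrm{be}}
\newcommand{\sym}{\sum_{\mathrm{sym}}}
\newcommand{\qq}{q^{\mathrm{II}}}
\newcommand{\qc}{q^{\mathrm{III}}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title[The Boltzmann equation for bosons without isotropy]
{Global Solutions and Relaxation to Bose--Einstein Equilibrium without Isotropy}
\author{Claude}
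\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially homogeneous Boltzmann equation for bosons in three dimensions without assuming isotropy. For hard spheres, and for kernels with any power degeneracy at low momentum, we prove that every initial density of finite mass and energy has a global renormalized measure-valued solution that conserves mass, momentum and energy and converges to the Bose--Einstein equilibrium. The convergence is strong at and above the critical temperature. Below it, the convergence is semi-strong and the excess mass concentrates at the mean velocity. Every renormalized solution agrees with the classical solution for as long as the latter exists. For kernels that are sufficiently enhanced at low momentum, we also prove that the condensate appears in finite time. Without isotropy the cubic collision term is not bounded by mass and energy. The proofs rest on the fact that it does have a quadratic lower bound against test functions that decrease with the occupation number.
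\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model and the problem of anisotropic data}
The velocities before and after an elastic collision are the vertices of a rectangle,
\begin{equation}\label{eq:rectangle}
 v_1,\qquad v_3=v_1+a,\qquad v_4=v_1+b,\qquad v_2=v_1+a+b,\qquad a\cdot b=0 .
\end{equation}
The collision exchanges the diagonals $\{v_1,v_2\}$ and $\{v_3,v_4\}$, whose common length we call $\ell$. Write $f_i=f(t,v_i)$. The equation of Nordheim \cite{Nor} and Uehling--Uhlenbeck \cite{UU} for a homogeneous Bose gas is
\begin{equation}\label{eq:BN}
 \partial_tf_1=Q(f)(v_1):=\iint_{\R^3\times\R^3}\Phi(|a|,|b|)\,q(f_1,f_2,f_3,f_4)\,\delta(a\cdot b)\,da\,db,
\end{equation}
where
\[
 q(\bx)=\xi_3\xi_4(1+\xi_1+\xi_2)-\xi_1\xi_2(1+\xi_3+\xi_4).
\]
Up to the unit of time, this is the equation with kernel $(4\pi)^{-2}|(v-v_*)\cdot\omega|\Phi$ considered in \cite{CL26,LL26}. Hard spheres correspond to $\Phi\equiv1$.

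For isotropic data the theory is well developed. Lu constructed global measure solutions and studied their convergence to equilibrium \cite{Lu04,Lu05}. Blow-up and condensation in finite time were proved by Escobedo and Vel\'azquez \cite{EV14,EV15}; see also Lu \cite{Lu13}. Cai and Lu obtained rates of semi-strong relaxation for kernels that degenerate like $\ell^{2\eta}$ at low momentum \cite{CL19,CL26}. Luo and Liu \cite{LL26}, whose paper is our starting point, showed that for $0\le\eta<1$ this relaxation forces condensation in finite time at every subcritical temperature.

These results depend on the fact that, for isotropic densities, the weak form of the cubic term is bounded in terms of mass and energy. Without isotropy the cubic integral has no such bound \cite{Lu04,LiLu}. Anisotropic solutions have been constructed for short times \cite{BE}, for small data at very high temperature \cite{LiLu}, and close to equilibrium \cite{OW,Zhou}; see the discussion in \cite[Section~1]{CL26}. To our knowledge, no global solution of any kind has been available for general anisotropic data, and hence no theorem that such data relax to equilibrium.

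We prove such a theorem under the following assumption.

\begin{assumption}\label{ass}
The function $\Phi\in C((0,\infty)^2)$ is symmetric. For some $b_0>0$ and $\eta>-1$, with $\eta_-=\max\{0,-\eta\}$,
\[
 b_0\min\{1,\ell\}^{2\eta}\le\Phi(|a|,|b|)\le\min\{1,\ell\}^{-2\eta_-},\qquad \ell^2=|a|^2+|b|^2 .
\]
\end{assumption}

For $\eta\ge0$ the upper bound is $\Phi\le1$. The assumption therefore covers hard spheres and all kernels of \cite{LL26}. It also allows $\eta\ge1$ and requires no monotonicity. It is in force throughout the paper.

\subsection{Basic concepts and notation}
Let $\br v=(1+|v|^2)^{1/2}$. An \emph{admissible datum} is a function $f_0\ge0$, $f_0\not\equiv0$, with $\br v^2f_0\in L^1(\R^3)$. After a translation we assume $\int vf_0=0$, and we set $N=\int f_0$ and $E=\int|v|^2f_0$. There is exactly one measure with these moments of the form
\begin{equation}\label{eq:Fbe}
 F_\be=f_\be\,dv+N_c\delta_0,\qquad f_\be=\frac1{e^{\alpha+\beta|v|^2}-1},\qquad \beta>0,\quad\alpha,N_c\ge0,\quad\alpha N_c=0;
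\end{equation}
see \cite{EMV,Lu04}. Its condensate mass is
\[
 N_c=\bigl(1-(\overline T/\overline T_c)^{3/5}\bigr)_+N,\qquad
 \frac{\overline T}{\overline T_c}=\frac{2\pi\zeta(3/2)^{5/3}}{3\zeta(5/2)}\frac E{N^{5/3}} .
\]
The entropy is $S(f)=\int s(f)\,dv$, where $s(\xi)=(1+\xi)\log(1+\xi)-\xi\log\xi$. As in \cite{CL26,LL26}, \emph{semi-strong} and \emph{strong} convergence refer respectively to
\[
 \|F\|^\circ=\int|v|^2\,d|F|,\qquad \|F\|=\int\br v^2\,d|F| .
\]

We describe the gas by a pair $(\nu,\mu)$, in the manner of DiPerna and Majda \cite{DM}. Here $\nu_{t,v}$ is a probability measure on $[0,\infty)$, the law of the occupation number $\xi$ at velocity $v$. The nonnegative measure $\mu_t$ on $\R^3$ is the mass carried by infinite occupation numbers, which we call the \emph{condensate}. Writing $\nu[g]=\int g\,d\nu$, we put
\[
 f_t(v)=\nu_{t,v}[\xi],\qquad F_t=f_t\,dv+\mu_t,\qquad m(t)=\mu_t(\R^3),\qquad \mathcal S(t)=\int\nu_{t,v}[s]\,dv .
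\]
An ordinary density $f$ corresponds to $\nu=\delta_f$ and $\mu=0$. Renormalized solutions are introduced in Definition~\ref{def:sol}. Statements about them, including limits as $t\to\infty$, are understood outside a null set of times.

A \emph{classical solution} on $[0,T]$ is a nonnegative solution $k\in C^1([0,T]\times\R^3)$ of \eqref{eq:BN} with $k+|\nabla_vk|\le C\br v^{-7}$. We write $B(u,r)$ for an open ball, $B_r=B(0,r)$, and $\wedge,\vee$ for minimum and maximum. Constants may depend on $\Phi$, $N$, $E$ and $S(f_0)$.

\subsection{Main results}

\begin{theorem}[Global existence and weak--strong uniqueness]\label{thm:exist}
Every admissible datum $f_0$ has a global renormalized solution, which conserves mass, momentum and energy.

If $k$ is a classical solution on $[0,T]$, then every renormalized solution with datum $f_0$ satisfies
\begin{equation}\label{eq:stability}
 \int\br v^2\,\nu_{t,v}\bigl[|\xi-k(t,v)|\bigr]\,dv+\|\mu_t\|\le e^{Ct}\|f_0-k(0)\|,\qquad t\le T,
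\end{equation}
where $C$ depends also on $k$. In particular, if $k(0)=f_0$, then $\nu=\delta_k$ and $\mu=0$ on $[0,T]$.
\end{theorem}

The solutions are obtained as subsequential limits of the regularized equations of Section~\ref{sec:reg}. The next two theorems hold for every such limit.

\begin{theorem}[Relaxation to Bose--Einstein equilibrium]\label{thm:relax}
For every admissible datum, $\mathcal S(t)$ is nondecreasing, $\mathcal S(t)\to S(f_\be)$, and
\begin{equation}\label{eq:relax}
 \|F_t-F_\be\|^\circ\le\int|v|^2\,\nu_{t,v}\bigl[|\xi-f_\be(v)|\bigr]\,dv+\|\mu_t\|^\circ\longrightarrow0
 \qquad\text{as }t\to\infty .
\end{equation}
If $\overline T\ge\overline T_c$, then $\|F_t-F_\be\|\to0$. If $\overline T<\overline T_c$, then $F_t\to F_\be$ narrowly and
\[
 \lim_{r\to0}\lim_{t\to\infty}F_t(B_r)=N_c>0 .
\]
\end{theorem}

By \eqref{eq:stability}, these conclusions apply to every classical solution that exists for all times, with no bound assumed uniformly in time. We also prove that the regularized equations relax in a time independent of the regularization (Proposition~\ref{prop:uniform}). Neither of these two statements involves a generalized notion of solution.

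When slow collisions are sufficiently frequent, relaxation leads to condensation in finite time. An example is the collision kernel $\max\{\ell,\ell^\gamma\}$ with $-1<\gamma<0$. In the next theorem, $\rho_t$ is the joint velocity distribution of two condensate particles; see Definition~\ref{def:sol}.

\begin{theorem}[Finite-time condensation]\label{thm:cond}
Let $-1<\eta<-1/2$ and $\overline T<\overline T_c$. There is a set $\mathcal N\subset(0,\infty)$ of finite Lebesgue measure such that, as $t\to\infty$ outside $\mathcal N$,
\[
 \|f_t-f_\be\|\to0,\qquad m(t)\to N_c,\qquad \rho_t(\{v=v'\})\to N_c^2 .
\]
If moreover $f_0(-v)=f_0(v)$, then $F_t(\{0\})\to N_c$ and $\|F_t-F_\be\|\to0$ along the same times.
\end{theorem}

Our solutions are weaker than Lu's isotropic measure solutions. They satisfy an inequality together with the conservation laws, and $\nu_{t,v}$ need not be a Dirac mass. Proposition~\ref{prop:exact} gives conditions under which the inequality is the exact equation. We do not prove uniqueness after blow-up, nor agreement with Lu's solutions after blow-up, and we obtain no rate in \eqref{eq:relax}. Theorem~\ref{thm:cond} excludes hard spheres, for which we prove condensation only in the limit $t\to\infty$.

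\subsection{Strategy of the proof}
Following the idea of renormalization \cite{DL}, we test \eqref{eq:BN} with $\psi(v,f(v))$, where $\psi\ge0$ is nonincreasing in its second argument and vanishes when that argument is large. The integrand of the weak form is then $q\cdot(\psi_1+\psi_2-\psi_3-\psi_4)$. Its cubic part is nonnegative if two opposite vertices are highly occupied, and so in particular if three vertices are. If only two adjacent vertices, say $v_2$ and $v_3$, are highly occupied, the leading term is
\[
 f_2f_3\,(f_4-f_1)(\psi_1-\psi_4).
\]
By the monotonicity of $\psi$, this is at least $-Cf_2f_3|v_2-v_3|$. The last factor cancels the singularity $|v_2-v_3|^{-1}$ of the collision measure. Thus the weak form is bounded below in terms of mass and energy. We use this observation in three ways.

First, it allows us to pass to the limit in an inequality. As in the work of Alexandre and Villani \cite{AV}, the conservation laws then take the place of the opposite inequality.

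Second, the Kruzhkov-type choice $\psi=\br v^2\one_{\{\xi<k\}}$ gives \eqref{eq:stability}; compare \cite{Kr}, the weighted $L^1$ estimate of \cite{DB}, and the weak--strong principles of \cite{Lions,BDS}.

Third, the choice $\psi=\br v^{3/2}(1-\xi/\kappa)_+$ with $\kappa$ small bounds the moment of order $5/2$ on average in time. This is a reverse Povzner estimate in the spirit of \cite{Lu99,MW}, applied only to the dilute part of the gas. Its cubic errors carry the small factor $\kappa$. It prevents energy from escaping to infinite velocities, and together with Lions' compactness theorem \cite{Lions} it gives Theorem~\ref{thm:relax}.

For Theorem~\ref{thm:cond} we keep the plan of \cite{LL26}: relaxation brings the excess mass close to the origin, and an estimate at all smaller scales shows that it condenses. The convexity inequalities used there require isotropy. We show instead that uncondensed mass in a small ball produces a large amount of entropy.

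\subsection{Organization of the paper}
Section~\ref{sec:form} defines renormalized solutions, and Section~\ref{sec:est} contains the estimates for the collision operator. Section~\ref{sec:reg} treats the regularized equations and the moment bound. Theorem~\ref{thm:exist} is proved in Section~\ref{sec:exist}, and Theorems~\ref{thm:relax} and~\ref{thm:cond} in Section~\ref{sec:long}.

\section{Renormalized formulation}\label{sec:form}

\subsection{The collision measure}
Let $\Sigma$ be the set of rectangles $\bv=(v_1,v_2,v_3,v_4)$ as in \eqref{eq:rectangle} with $a,b\ne0$. Put $d\sigma_{v_1}=\delta(a\cdot b)\,da\,db$ and $d\sigma=dv_1\,d\sigma_{v_1}$. Fixing a diagonal or a side gives the usual representations
\begin{equation}\label{eq:sigma}
 d\sigma_{v_1}=\frac\ell4\,dv_2\,d\mathbf n=\frac1{|a|}\,da\,dS(b).
\end{equation}
In the first, $\mathbf n\in\mathbb S^2$ and $v_{3,4}=(v_1+v_2\pm\ell\mathbf n)/2$. In the second, $dS$ is area on the plane $a^\perp$. In particular, on a compact subset of $\Sigma$, the image of $\sigma_{v_1}$ under each of $v_2,v_3,v_4$ has a density bounded uniformly in $v_1$. Since $2\eta_-<2$,
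\begin{equation}\label{eq:Phi}
 \ell\Phi\le\ell+\ell^{-1},\qquad \int_{a^\perp}\Phi A\,dS\le\int_{a^\perp}A\,dS+C\sup A\qquad(A\ge0).
\end{equation}

For a function $\psi(v,\xi)$ we write $\psi_i=\psi(v_i,\xi_i)$ and
\[
 \Delta\psi=\psi_1+\psi_2-\psi_3-\psi_4,\qquad I_\psi=q(\bx)\,\Delta\psi .
\]
The eight relabelings of a rectangle preserve $\sigma$, $\Phi$ and $I_\psi$. The sum of an expression over these relabelings is denoted by $\sym$. We split $q=\qq+\qc$ into its quadratic and cubic parts, and set
\[
 q^\infty=\partial_{\xi_1}q=\xi_3\xi_4-\xi_2(1+\xi_3+\xi_4),\qquad I^\infty_\psi=q^\infty\,(\psi_2-\psi_3-\psi_4).
\]
If $\psi$ vanishes for large $\xi$, then $I_\psi/\xi_1\to I_\psi^\infty$ as $\xi_1\to\infty$.

\subsection{Renormalized solutions}
A \emph{test function} is a compactly supported Lipschitz function $\psi(t,v,\xi)\ge0$ on $[0,\infty)\times\R^3\times[0,\infty)$ that is nonincreasing in $\xi$. Suppressing $t$, we associate with it
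\[
 \Psi(v,\xi)=\int_\xi^\infty\psi(v,z)\,dz,\qquad
 \omega_\psi(x,y)=\sup_{\xi,\xi'\ge0}(\xi-\xi')\bigl(\psi(x,\xi)-\psi(y,\xi')\bigr)\ge0 .
\]
Let $\mathcal K_\psi$ be the upper semicontinuous envelope on $[0,\infty)\times\R^6$ of
\begin{equation}\label{eq:K}
 (t,v_1,v_3)\longmapsto\frac1{|a|}\int_{a^\perp}\Phi\,\omega_\psi(v_1+b,v_3+b)\,dS(b),\qquad a=v_3-v_1\ne0 .
\end{equation}
Suppose that $\psi$ vanishes for $|v|\ge R$ and for $\xi\ge K$. By monotonicity, $\omega_\psi(x,y)\le K\operatorname{Lip}(\psi)|x-y|$. Also $\omega_\psi$ is bounded, and it vanishes unless $x$ or $y$ lies in $B_R$. Hence $\mathcal K_\psi$ is bounded, by \eqref{eq:Phi}.

For $\psi=w(v)(1-\xi/K)_+$ there is a better bound,
\begin{equation}\label{eq:omega}
 \omega_\psi(x,y)\le\frac{K\,(w(x)-w(y))^2}{4\,(w(x)\vee w(y))} .
\end{equation}
Indeed, by symmetry it is enough to consider $\xi'\le\xi\le K$. With $z=(\xi-\xi')/K$, the expression in the supremum is at most $Kz[(w(x)-w(y))_+-w(x)z]$, and we maximize over $z$.

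\begin{definition}\label{def:sol}
A measurable family $(\nu,\mu)$ is a \emph{renormalized solution} with datum $f_0$ if $\int(1,v,|v|^2)\,dF_t=(N,0,E)$ for almost every $t$, and if there are measurable families $\pi,\pi^\infty,\rho$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item For $dt\,d\sigma$-almost every $(t,\bv)$, $\pi_{t,\bv}$ is a probability law for $(\xi_1,\dots,\xi_4)$ under which $\xi_i$ has law $\nu_{t,v_i}$ and any three of the $\xi_i$ are independent.
\item For $dt\,\mu_t(dv_1)\,d\sigma_{v_1}$-almost every $(t,\bv)$, $\pi^\infty_{t,\bv}$ is a probability law for $(\xi_2,\xi_3,\xi_4)$ under which $\xi_i$ has law $\nu_{t,v_i}$.
\item $\rho_t$ is a nonnegative measure on $\R^3\times\R^3$ with both marginals equal to $m(t)\mu_t$.
\item For every test function,
\begin{equation}\label{eq:ren}
 \int\Psi(0,v,f_0)\,dv+\int_0^\infty\!\!\int\nu_{t,v}[\partial_t\Psi]\,dv\,dt\ge\int_0^\infty\mathcal Q_t[\psi]\,dt,
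\end{equation}
where
\[
 \mathcal Q_t[\psi]=\frac14\int\Phi\,\pi[I_\psi]\,d\sigma+\iint\Phi\,\pi^\infty[I^\infty_\psi]\,d\sigma_{v_1}\,\mu_t(dv_1)-\int\mathcal K_\psi\,d\rho_t .
\]
\end{enumerate}
\end{definition}

The negative parts of the integrands are integrable by Lemma~\ref{lem:lower} below. The first two terms of $\mathcal Q_t$ are the exact contributions of rectangles with no vertex and with one vertex in the condensate. The third is a lower bound for the rest.

If $\psi=\varphi(t,v)^2(1-\xi/K)_+$ with $\varphi$ smooth, then $\mathcal K_\psi\le C|v_1-v_3|$ by \eqref{eq:omega}. The third term then vanishes whenever $\mu_t$ is a multiple of a Dirac mass. This leads to the two-component equation of \cite{ST,Spohn}, whose exchange term $Q_0$ is defined by
\[
 \int\varphi\,Q_0(f)\,dv=\int\Phi\,q^\infty(f_2,f_3,f_4)\,(\varphi_2-\varphi_3-\varphi_4)\,d\sigma_0 .
\]

\begin{proposition}[Consistency]\label{prop:exact}
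Suppose that on an open time interval $J$ a renormalized solution has $\mu_t=m(t)\delta_0$, that $\nu_t=\delta_{f_t}$ whenever $m(t)>0$, and that
\[
 \int_J\Bigl\{\int\Phi\,(|v_1|^2+|v_2|^2)\,\pi[|q|]\,d\sigma+m(t)\int\Phi\,|v_2|^2|q^\infty(f_2,f_3,f_4)|\,d\sigma_0\Bigr\}dt<\infty .
\]
Then $\partial_tf=Q(f)+m\,Q_0(f)$ in $J\times(\R^3\setminus\{0\})$.
\end{proposition}

\begin{proof}
Take $\psi=\varphi^2(1-\xi/K)_+$ with $\varphi\in C_c^\infty(J\times(\R^3\setminus\{0\}))$, and let $K\to\infty$ by dominated convergence. Each monomial of $q$ is a product of at most three distinct variables, so $\pi[q]=q(f_1,\dots,f_4)$. Every nonnegative $C_c^\infty$ function is a limit in $C_c^\infty$ of squares. Hence $\partial_tf-Q(f)-mQ_0(f)$ is a nonnegative measure. Integrate it against $\vartheta(t)|v|^2$, where $0\le\vartheta\in C_c^\infty(J)$. Both collision terms give zero, and $\int|v|^2f_t=E$ is constant. So the measure vanishes.
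\end{proof}

\section{Estimates for the collision operator}\label{sec:est}

\subsection{Lower bound for the cubic term}

\begin{lemma}\label{lem:cubic}
Let $\psi(v,\xi)\ge0$ vanish for $\xi\ge K$, and let $M\ge2K$. Then
\begin{equation}\label{eq:cubic}
 \qc\,\Delta\psi\ge-\frac12\sym\xi_2\xi_3\,\omega_\psi(v_1,v_4)\one_{\{\xi_2\wedge\xi_3>M\}}-\sym\psi_1\xi_1\xi_2\xi_3\one_{\{\xi_2\wedge\xi_3\le M\}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $H=\{i:\xi_i>M\}$. If $H$ has at most one element, the claim follows from
\[
 \qc\Delta\psi=\sym\psi_1\bigl[\tfrac12\xi_3\xi_4(\xi_1+\xi_2)-\xi_1\xi_2\xi_3\bigr].
\]
Suppose that $H$ contains a diagonal, say $\{3,4\}$. Then $\Delta\psi=\psi_1+\psi_2\ge0$. If it is positive, we may assume $\xi_1<K$, and then $\qc\ge\xi_2[\xi_3\xi_4-\xi_1(\xi_3+\xi_4)]\ge0$.

In the remaining case $H$ is a side, say $\{2,3\}$, and
\begin{align*}
 \qc\Delta\psi&=\bigl[\xi_2\xi_3(\xi_4-\xi_1)+\xi_1\xi_4(\xi_3-\xi_2)\bigr](\psi_1-\psi_4)\\
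 &\ge-\xi_2\xi_3\,\omega_\psi(v_1,v_4)-\psi_1\xi_1\xi_2\xi_4-\psi_4\xi_4\xi_3\xi_1 .
\end{align*}
Each side occurs twice in the first sum of \eqref{eq:cubic}. The last two terms occur in the second sum, because $\xi_1,\xi_4\le M$.
\end{proof}

Let $\Sigma_\delta$ be the compact set of rectangles with sides at least $\delta$ and vertices in $\overline B_{1/\delta}$.

\begin{lemma}\label{lem:lower}
Let $\psi$ be a test function that vanishes for $|v|\ge R$ and for $\xi\ge K$, and let $M\ge2K\vee1$. Then
\begin{equation}\label{eq:lower}
 I_\psi\ge-\frac12\sym(\xi_2-M)_+(\xi_3-M)_+\,\omega_\psi(v_1,v_4)-C_{M,\psi}\,\mathcal R,
\end{equation}
where
\[
 \mathcal R=\sym\one_{\{|v_1|\le R\}}\bigl[\xi_2(\xi_1\wedge1)+\xi_2(\xi_3\wedge1)+\xi_3(\xi_2\wedge1)\bigr].
\]
Put $\xi_i=f(v_i)$. Uniformly over $f\ge0$ with $\|f\|\le C_0$,
\begin{equation}\label{eq:R}
 \int\Phi\mathcal R\,d\sigma\le C,\qquad \lim_{\delta\to0}\int_{\Sigma\setminus\Sigma_\delta}\Phi\mathcal R\,d\sigma=0 .
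\end{equation}
Moreover, the negative parts of the integrands in $\mathcal Q_t[\psi]$ have integrals bounded uniformly in $t$.
\end{lemma}

\begin{proof}
We have $\qq\Delta\psi\ge-\sym\psi_1\xi_1\xi_2\ge-C\mathcal R$. The second sum in \eqref{eq:cubic} is at most $C\mathcal R$, since $\psi_1\xi_1\le C\one_{\{|v_1|\le R\}}$. In the first sum, use $\xi_2\xi_3\le(\xi_2-M)(\xi_3-M)+M(\xi_2+\xi_3)$. This proves \eqref{eq:lower}.

By \eqref{eq:sigma} and \eqref{eq:Phi}, each term of $\int\Phi\mathcal R\,d\sigma$ has the form
\[
 \iint f(x)\,(f(y)\wedge1)\,W(x,y)\,dx\,dy,\qquad W(x,y)\le C\bigl(|x-y|+|x-y|^{-1}\bigr),
\]
where $W$ is an integral over a sphere or over a disc of radius at most $R$. This gives the first bound in \eqref{eq:R}. Pairs with $|x-y|<\varepsilon$ or $|x|\vee|y|>1/\varepsilon$ contribute $O(\varepsilon)$. For all other pairs and $\delta$ small, the part of the sphere or disc outside $\Sigma_\delta$ has area $O_\varepsilon(\delta^2)$, and $\Phi\le C_\varepsilon$. This gives the limit.

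The same bounds apply to $\pi[\mathcal R]$ by independence, and the integral of the first term of \eqref{eq:lower} is controlled by $N^2\sup\mathcal K_\psi$. For $I_\psi^\infty$, divide \eqref{eq:lower} by $\xi_1$ and let $\xi_1\to\infty$. Each remaining term depends on a single $\xi_j$, and is estimated as before with $\mu_t$ in place of $f(x)\,dx$.
\end{proof}

\subsection{A bilinear estimate}

\begin{lemma}\label{lem:radon}
For $A,B\ge0$ and every $v_1$,
\[
 \int A(v_2)B(v_3)\,d\sigma_{v_1}\le C\|A\|_{L^{6/5}}\|B\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Take $v_1=0$, and let $RA(\mathbf n,r)$ be the integral of $A$ over the plane $x\cdot\mathbf n=r$. By \eqref{eq:sigma} and Cauchy--Schwarz, the left side is
\[
 \int B(a)\,\frac{RA(a/|a|,|a|)}{|a|}\,da\le\|B\|_{L^2}\Bigl(\int_{\mathbb S^2}\int_\R(RA)^2\,dr\,d\mathbf n\Bigr)^{1/2}.
\]
The last double integral equals $2\pi\iint A(x)A(y)|x-y|^{-1}dx\,dy$. Apply the Hardy--Littlewood--Sobolev inequality.
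\end{proof}

\subsection{Compactness}
For $\zeta\in C_c^\infty((0,\infty)^2)$ put
\[
 Q_\zeta^+(A,B)(v_1)=\int\zeta(|a|,|b|)\,A(v_3)B(v_4)\,d\sigma_{v_1}.
\]
We use two classical results. The first is Lions' estimate \cite[Part~I, Theorem~IV.1]{Lions},
\begin{equation}\label{eq:Lions}
 \|Q^+_\zeta(A,B)\|_{H^1}\le C_\zeta\|A\|_{L^1}\|B\|_{L^2}.
\end{equation}
After localization, it shows that $Q_\zeta^+$ maps bounded subsets of $L^\infty\times L^\infty$ to precompact subsets of $L^2_{\rm loc}$. The second is that a nonzero $g\ge0$ with $\br v^2g\in L^1$ and $g_1g_2=g_3g_4$ $\sigma$-almost everywhere is a Maxwellian \cite{Lions,Vil}. The following consequence also goes back to \cite{Lions}.

\begin{lemma}\label{lem:rigid}
Let $\phi^j:\R^3\to[0,1]$, and suppose that $\phi^j_1\phi^j_2-\phi^j_3\phi^j_4\to0$ in measure on compact subsets of $\Sigma$. Then a subsequence converges in $L^1_{\rm loc}$ either to $0$ or to $e^{-P}$, where $P(v)=c_0+c_1\cdot v+c_2|v|^2\ge0$.
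\end{lemma}

\begin{proof}
Let $\phi$ be a weak-$*$ limit. If $\phi=0$, the convergence is strong because $\phi^j\ge0$. Otherwise fix a ball $B$. The function $L_\zeta\phi(v_1)=\int\zeta\phi_2\,d\sigma_{v_1}$ is the convolution of $\phi$ with a continuous compactly supported kernel. We can choose $\zeta\ge0$ so that this kernel is positive on any given annulus, and hence so that $L_\zeta\phi\ge c>0$ on $B$. Now $L_\zeta\phi^j\to L_\zeta\phi$ uniformly on $B$, and
\[
 \phi^jL_\zeta\phi^j-Q^+_\zeta(\phi^j,\phi^j)\to0\quad\text{in }L^1(B).
\]
By \eqref{eq:Lions}, $\phi^j\to\phi$ in $L^1(B)$. Therefore $\phi_1\phi_2=\phi_3\phi_4$, and $\phi e^{-|v|^2}$ is a Maxwellian.
\end{proof}

\section{Regularized equations and the moment estimate}\label{sec:reg}

\subsection{The regularized equations}
Let $\xi_{[1]}\ge\dots\ge\xi_{[4]}$ be the numbers $\xi_i$ in decreasing order. Define
\[
 \varrho=\frac{\xi_1\wedge\xi_2}{1+\xi_3\vee\xi_4}\vee\frac{\xi_3\wedge\xi_4}{1+\xi_1\vee\xi_2},\qquad
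 \theta_n(\bx)=1\wedge\max\{0,\,2-\xi_{[3]}/n,\,\varrho-2\}.
\]
Thus $\theta_n=1$ if $\xi_{[3]}\le n$ or $\varrho\ge3$, and $\theta_n=0$ unless $\xi_{[3]}<2n$ or $\varrho>2$. Let $\chi_n$ be the indicator of the rectangles with vertices in $B_n$ and sides at least $1/n$. We solve
\begin{equation}\label{eq:reg}
 \partial_tf^n_1=\int\Phi\,\chi_n\,(\theta_nq)(f^n_1,\dots,f^n_4)\,d\sigma_{v_1},\qquad f^n|_{t=0}=(f_0\wedge n+n^{-6})\one_{B_n}.
\end{equation}

\begin{lemma}
Equation \eqref{eq:reg} has a unique global solution in $C^1([0,\infty);L^\infty(B_n))$. It is bounded away from zero on $[0,T]\times B_n$ for every $T$.
\end{lemma}

\begin{proof}
The right side is locally Lipschitz in $L^\infty(B_n)$, and it is at least $-Cf^n_1$ while $f^n$ is bounded. So there is a unique local solution, and it is bounded away from zero. It conserves mass by symmetry. It remains to bound $Y(t)=\sup_{\tau\le t}\|f^n(\tau)\|_{L^\infty}$.

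Consider a point where $f^n_1\ge Y(t)/2$. On a rectangle with $\varrho>2$, the more highly occupied diagonal must then be $\{1,2\}$, so $q\le0$. On a rectangle with $\xi_{[3]}<2n$,
\[
 |q|\le Cn\,\xi_{[1]}\xi_{[2]}\le CnY(t)\,(f_2^n+f_3^n+f_4^n).
\]
Hence $\partial_tf_1^n\le C_nY(t)$ at such a point. It follows that $Y(t)\le Y(0)+Y(t)/2+C_n\int_0^tY$, and Gronwall's lemma applies.
\end{proof}

We extend $f^n$ by zero. The factor $\chi_n\theta_n$ is invariant under relabeling. So mass, momentum and energy are conserved, and
\begin{equation}\label{eq:weakn}
 \frac d{dt}\int\Psi(t,v,f^n)\,dv=\int(\partial_t\Psi)(t,v,f^n)\,dv-\frac14\int\Phi\chi_n\theta_nI_\psi\,d\sigma .
\end{equation}
With $G=s'(f^n)=\log(1+1/f^n)$ and $\mathsf D=q\,\Delta G$, we also have
\begin{equation}\label{eq:H}
 \frac d{dt}S(f^n)=D_n(f^n):=\frac14\int\Phi\chi_n\theta_n\,\mathsf D\,d\sigma .
\end{equation}
Drop the index $n$ for a moment, and put $\phi=f/(1+f)=e^{-G}$, $x=G_1+G_2$ and $y=G_3+G_4$. Then $\mathsf D=\prod_i(1+f_i)\,(e^{-x}-e^{-y})(y-x)$, and therefore
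\begin{equation}\label{eq:D}
 \mathsf D\ge(1+f_1)(\phi_1\phi_2-\phi_3\phi_4)^2,\qquad \mathsf D\ge f_1f_2\,(1-x/y)_+^2 .
\end{equation}
For the second inequality, let $x\le y$. Then $\mathsf D=f_1f_2(1+f_3)(1+f_4)(1-e^{x-y})(y-x)$. Both $1+f_3$ and $1+f_4$ are at least $(1-e^{-y})^{-1}$, and $y-x\ge1-e^{x-y}\ge(1-x/y)(1-e^{-y})$ by concavity. We shall also use $(1+f)^{-1}\le G\le f^{-1}$.

Since $s(\xi)\le C\xi^{3/4}$, the functions $s(f)$ with $\|f\|\le C_0$ are equi-integrable, and H\"older's inequality gives $\int_{|v|>R}s(f)\le CR^{-3/4}$. In particular $S(f^n(0))\to S(f_0)>0$. From now on $n$ is large. Then \eqref{eq:H} gives
\begin{equation}\label{eq:Dint}
 \tfrac12S(f_0)\le S(f^n(t))\le C,\qquad \int_0^\infty D_n(f^n(t))\,dt\le C .
\end{equation}
Since also $s(\xi)^2\le C(\xi\wedge1)(1+\xi)$, Cauchy--Schwarz yields $R_0\ge1$ and $c>0$ such that
\begin{equation}\label{eq:bulk}
 \int_{B_{R_0}}f^n(t)\wedge1\,dv\ge c\qquad\text{for all }t\text{ and }n .
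\end{equation}

\subsection{The moment estimate}

\begin{proposition}\label{prop:moment}
Let $\mathcal M(f)=\int\br v^{5/2}f\,dv$. Uniformly in $n$ and $T$,
\[
 \int_0^T\mathcal M(f^n(t))\,dt\le C(1+T).
\]
\end{proposition}

\begin{proof}
Write $f=f^n(t)$, $\mathcal M=\mathcal M(f)$ and $w=\br v^{3/2}$. For $\kappa\in(0,1/3)$, to be chosen, set
\[
 \psi=w\,(1-\xi/\kappa)_+,\qquad l=f\one_{\{f\le2\kappa\}},\qquad \mathcal B(t)=\int\!\!\int_0^{f(v)}\psi(v,\xi)\,d\xi\,dv .
\]
Then $0\le\mathcal B\le C$, so it suffices to prove $\mathcal B'\ge c\mathcal M-C$.

Let $\Omega=\{\xi_{[3]}\le n\}$. Outside $\Omega$, three of the $f_i$ exceed $1$, say $f_2,f_3,f_4$. If $\psi_1\ne0$, then $f_1<1/3$, so $f_3f_4\ge f_1(1+f_3+f_4)$ and $q\ge0$. Thus $I_\psi\ge0$ outside $\Omega$, and
\[
 \mathcal B'\ge\frac14\int_\Omega\Phi\chi_n\,(\qq+\qc)\,\Delta\psi\,d\sigma .
\]

\step{Step 1: The cubic term is at least $-C\kappa\mathcal M$.}
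Apply Lemma~\ref{lem:cubic} with $M=2\kappa$. For the first sum we estimate \eqref{eq:K}. Put $\mathbf n=a/|a|$ and $A^2=1+(v_1\cdot\mathbf n)^2\vee(v_3\cdot\mathbf n)^2$. The points $x=v_1+b$ and $y=v_3+b$ have the same projection $z$ onto $a^\perp$, and
\[
 \br x^2\vee\br y^2=A^2+|z|^2,\qquad |\br x^2-\br y^2|\le2A|a| .
\]
By \eqref{eq:omega} and the inequality $1-\tau^{3/4}\le1-\tau$ on $[0,1]$,
\[
 \omega_\psi(x,y)\le\kappa A^2|a|^2(A^2+|z|^2)^{-5/4}.
\]
So \eqref{eq:K} is at most $C\kappa|a|A^{3/2}\le C\kappa(\br{v_1}^{5/2}+\br{v_3}^{5/2})$, and the first sum contributes at most $C\kappa\mathcal M$.

A term of the second sum is at most $2\kappa w_1l_1f_2+w_1l_1l_2f_3$. Since $l\le f\wedge1$, splitting at $|x-y|=1$ gives
\begin{equation}\label{eq:pair}
 \iint\bigl(w(x)+w(y)\bigr)f(x)\,l(y)\bigl(|x-y|+|x-y|^{-1}\bigr)\,dx\,dy\le C\mathcal M .
\end{equation}
This bounds the integral of $2\kappa w_1l_1f_2$ by $C\kappa\mathcal M$. In $w_1l_1l_2f_3$, both $v_1$ and $v_2$ are adjacent to $v_3$. Let $v_j$ be the one farther from $v_3$, at distance $r$. Then $w_1\le C(w_j+w_3)$. Bound the other factor $l$ by $2\kappa$, and integrate the other vertex over its disc of radius $r$. By \eqref{eq:sigma} this produces a factor at most $\pi(r+r^{-1})$, and \eqref{eq:pair} gives $C\kappa\mathcal M$ again.

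\step{Step 2: Reduction of the quadratic term.}
By symmetry, the quadratic term equals
\[
 \int_{\Omega\cap\{|v_2|\le|v_1|\}}\Phi\chi_n\,f_1f_2\,(\psi_3+\psi_4-\psi_1-\psi_2)\,d\sigma .
\]
For $R\ge R_0$ let $U=\{|v_2|\le R,\ |v_1|\ge100R\}$. We have $\psi_if_i\le w_il_i$ and $\ell\le2|v_1|$. Hence the term with $\psi_2$ is at least $-C$, and the term with $\psi_1$, restricted to the complement of $U$, is at least $-CR^{-2}\mathcal M-C_R$. We discard $\psi_3+\psi_4$ outside $U$.

On $U$ we have $b_0\le\Phi\le1$ and $w_3,w_4\le2w_1$. Define
\[
 \Pi=\begin{cases}f_1f_2,&f_1\le\kappa,\\ f_1(f_2\wedge1),&f_1>\kappa,\end{cases}
 \qquad h=(f/\kappa)\wedge1 .
\]
In both cases $f_1f_2(\psi_3+\psi_4-\psi_1)\ge\Pi\,(\psi_3+\psi_4-w_1)$. Moreover $\psi_j=w_j(1-h_j)$, and $h_3+h_4\ge1$ outside $\Omega$. Therefore, on $U$,
\begin{equation}\label{eq:onU}
 \one_\Omega f_1f_2(\psi_3+\psi_4-\psi_1)\ge\Pi\,(w_3+w_4-w_1)-3\Pi w_1(h_3+h_4).
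\end{equation}
Now $\Pi\le l_1f_2+f_1(f_2\wedge1)$. Apply Lemma~\ref{lem:radon}, with $v_2$ fixed for the first term and $v_1$ fixed for the second:
\[
 \int\Pi w_1(h_3+h_4)\,d\sigma\le C\bigl(\|wl\|_{L^{6/5}}+\|f\wedge1\|_{L^{6/5}}\bigr)\|h\|_{L^2}\le C_\kappa .
\]
Here we used $(wl)^{6/5}\le\br v^2f$ and $h^2\le f/\kappa$.

\step{Step 3: The main term.}
Energy conservation gives $\br{v_3}^2+\br{v_4}^2\ge\br{v_1}^2$, so $w_3+w_4-w_1\ge0$ everywhere. On half of the sphere in \eqref{eq:sigma}, both sides of the rectangle lie in $[\ell/2,\sqrt3\,\ell/2]$. For such rectangles in $U$ we have $\br{v_3},\br{v_4}\le0.9|v_1|$. Thus $\chi_n=1$ whenever $\Pi\ne0$, and
\[
 w_3+w_4\ge\frac{\br{v_3}^2+\br{v_4}^2}{(0.9\br{v_1})^{1/2}}\ge1.05\,w_1 .
\]
By \eqref{eq:bulk} and $\Pi\ge f_1(f_2\wedge1)$, the first term on the right of \eqref{eq:onU} contributes at least $c_*\mathcal M-C_R$. The constant $c_*>0$ is independent of $R$ and $\kappa$. Altogether,
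\[
 \mathcal B'\ge(c_*-C\kappa-CR^{-2})\,\mathcal M-C_{\kappa,R}.
\]
Choose $\kappa$ small and $R$ large.
\end{proof}

\section{Global existence and weak--strong uniqueness}\label{sec:exist}

\subsection{Passage to the limit}

\begin{proof}[Proof of existence in Theorem~\ref{thm:exist}]
We extract subsequences without relabeling.

\step{Step 1: The measures $\nu$ and $\pi$.}
Let $\psi=\varphi(v)g(\xi)$, where $\varphi,g\ge0$ are Lipschitz with compact support and $g$ is nonincreasing. By \eqref{eq:weakn} and Lemma~\ref{lem:lower}, the bounded functions $t\mapsto\int\Psi(v,f^n)\,dv$ have derivatives bounded above, uniformly in $n$. Countably many such $\Psi$ span a dense subspace of $C_c(\R^3\times[0,\infty))$. By Helly's theorem and the mass bound, we may assume that for every $t$ the sequence $f^n(t)$ generates a Young measure $\nu_{t,v}$:
\begin{equation}\label{eq:young}
 g(f^n(t,\cdot))\overset*\rightharpoonup\nu_{t,\cdot}[g]\quad\text{in }L^\infty(\R^3),\qquad g\in C_b([0,\infty)).
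\end{equation}
For almost every $t$ it agrees with the Young measure generated in $(t,v)$, so it can be taken jointly measurable.

Let $\pi_{t,\bv}$ be the Young measure generated by $(f^n_1,\dots,f^n_4)$ with respect to $dt\,d\sigma$. Up to relabeling, any three vertices are $v_1,v_3,v_4$. Fix $t$, and let $A_i^n=\varphi_i\,g_i(f^n)$ with $\varphi_i,g_i\in C_c$, with weak-$*$ limits $A_i$. By \eqref{eq:sigma}, testing $Q_\zeta^+(A^n_3,A^n_4)$ against a fixed bounded function amounts to integrating $A_3^n\otimes A_4^n$ against a fixed bounded kernel. So $Q_\zeta^+(A^n_3,A^n_4)\to Q_\zeta^+(A_3,A_4)$ weakly, and then strongly by \eqref{eq:Lions}. Consequently
\[
 \int\zeta\,A_1^n(v_1)A_3^n(v_3)A_4^n(v_4)\,d\sigma\to\int\zeta\,A_1(v_1)A_3(v_3)A_4(v_4)\,d\sigma .
\]
Integration in time gives property (i).

\step{Step 2: The measures $\mu$ and $\rho$.}
Let $F_t$ be the weak-$*$ limit of $f^n\,dv$ in the dual of $L^1((0,\infty);C_0(\R^3))$. By Proposition~\ref{prop:moment}, $F_t$ has moments $(N,0,E)$ for almost every $t$. For $M\in\mathbb N$ put $e^n_M=(f^n-M)_+$. By \eqref{eq:young}, $\mu_t:=F_t-f_t\,dv$ is nonnegative, and $e^n_M$ converges to
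\[
 \mu_{t,M}=\mu_t+\nu_{t,v}[(\xi-M)_+]\,dv .
\]
These measures decrease to $\mu_t$ as $M\to\infty$. By \eqref{eq:young} and the energy bound, the mass $\int e^n_M\,dv=\int f^n-\int f^n\wedge M$ converges to $\mu_{t,M}(\R^3)$ for almost every $t$. Hence the limit $\rho_{t,M}$ of $e^n_M\otimes e^n_M$ has marginals $\mu_{t,M}(\R^3)\,\mu_{t,M}$. The decreasing limit $\rho_t=\lim_M\rho_{t,M}$ satisfies (iii).

\step{Step 3: The measure $\pi^\infty$.}
On $[0,\infty)\times\Sigma\times[0,\infty)^3$ consider the measures
\[
 e^n_M(t,v_1)\,\delta_{(f_2^n,f_3^n,f_4^n)}\,dt\,d\sigma,
\]
and let $\Gamma_M$ be their vague limit. On a compact subset of $\Sigma$ we have $\sigma_{v_1}(f_j^n>L)\le C/L$ for $j=2,3,4$, uniformly in $v_1$. So no mass escapes to $\xi_j=\infty$.

Let $\zeta\in C_c(\Sigma)$ and $g\in C_b([0,\infty))$. By \eqref{eq:sigma},
\[
 \int\zeta\,g(f^n_j)\,d\sigma_{v_1}=\int W_j(v_1,v)\,g(f^n(t,v))\,dv\qquad\text{with }W_j\in C_c(\R^6).
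\]
For each $t$ this converges uniformly in $v_1$, by \eqref{eq:young}. Therefore the $(t,\bv,\xi_j)$-marginal of $\Gamma_M$ is $dt\,\mu_{t,M}(dv_1)\,d\sigma_{v_1}\,\nu_{t,v_j}$. The decreasing limit $\Gamma=\lim_M\Gamma_M$ then disintegrates as $dt\,\mu_t(dv_1)\,d\sigma_{v_1}\,\pi^\infty_{t,\bv}$, with $\pi^\infty$ as in (ii).

\step{Step 4: The inequality.}
Fix a test function, and let $K,M$ be as in Lemma~\ref{lem:lower}. By \eqref{eq:weakn}, the left side of \eqref{eq:ren} equals
\[
 \lim_{n\to\infty}\frac14\iint\Phi\chi_n\theta_nI_\psi\,d\sigma\,dt .
\]
Choose $\zeta_\delta\in C_c(\Sigma;[0,1])$ equal to $1$ on $\Sigma_\delta$. For $L\ge K$ put $g_L(\xi)=1\wedge(2-\xi/L)_+$ and
\[
 Z=\zeta_\delta\,g_L(\xi_{[2]}),\qquad Z^\infty=\zeta_\delta\,g_L(\xi_2\vee\xi_3\vee\xi_4),
\]
taking $\zeta_\delta$ invariant under relabeling. For large $n$ we have $\chi_n\theta_n=1$ on the support of $Z$, and so $0\le\chi_n\theta_n-Z\le1-Z$.

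Let $M'\ge2L$. Where $Z\ne0$, at most one $\xi_i$ exceeds $M'$, and $I_\psi$ is affine in $\xi_i$ for $\xi_i\ge K$. Hence
\[
 ZI_\psi=(ZI_\psi)(\xi_1\wedge M',\dots,\xi_4\wedge M')+\frac12\sym(\xi_1-M')_+\,Z^\infty I_\psi^\infty .
\]
The first term and $Z^\infty I^\infty_\psi$ are bounded and continuous. Letting $n\to\infty$ and then $M'\to\infty$, we obtain
\begin{equation}\label{eq:mainlimit}
 \lim_{n\to\infty}\frac14\iint\Phi ZI_\psi\,d\sigma\,dt=\frac14\iint\Phi\,\pi[ZI_\psi]\,d\sigma\,dt+\int\Phi Z^\infty I_\psi^\infty\,d\Gamma .
\end{equation}

For the remainder we use \eqref{eq:lower}. Where $\xi_{[2]}>L$ we have $\mathcal R\le CL^{-1}\sum_{i\ne j}\xi_i\xi_j$, and $\int_{\Sigma_\delta}\Phi f_i^nf_j^n\,d\sigma\le C_\delta$ for $i\ne j$. Together with \eqref{eq:R} and the upper semicontinuity of $\mathcal K_\psi$, this gives
\[
 \liminf_{n\to\infty}\frac14\iint\Phi(\chi_n\theta_n-Z)I_\psi\,d\sigma\,dt
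 \ge-\iint\mathcal K_\psi\,d\rho_{t,M}\,dt-C_{M,\psi}\bigl(o_\delta(1)+C_\delta/L\bigr).
\]
Add this to \eqref{eq:mainlimit}, and let $L\to\infty$, then $\delta\to0$, then $M\to\infty$. Fatou's lemma applies because the negative parts are integrable. The result is \eqref{eq:ren}.
\end{proof}

\subsection{Weak--strong uniqueness}

\begin{proof}[Proof of \eqref{eq:stability}]
Put $w=\br v^2$, and let $X(t)$ be the left side of \eqref{eq:stability}. The decay of $k$ implies that it conserves mass and energy. Hence
\begin{equation}\label{eq:XY}
 X(t)=2Y(t)+\int w\,(f_0-k(0))\,dv,\qquad Y(t)=\int w\,\nu_{t,v}[(k-\xi)_+]\,dv .
\end{equation}
Let $h(z)=1\wedge(z-1)_+$ and $\psi=w\,h((k-\xi)/\varepsilon)$. After a cutoff in time this is a test function. We have $\partial_t\Psi=\psi\,Q(k)$, and $\Psi\uparrow w(k-\xi)_+$ as $\varepsilon\downarrow0$. All constants below are independent of $\varepsilon$.

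\step{Step 1: The kernel $\mathcal K_\psi$ is bounded.}
Let $\xi\ge\xi'$. The product $(\xi-\xi')(\psi(x,\xi)-\psi(y,\xi'))$ can be positive only if $\xi\le k(x)$. If the value of $h$ at $(x,\xi)$ exceeds its value at $(y,\xi')$, then $\xi-\xi'<k(x)-k(y)$. The product is therefore at most
\[
 \min\bigl\{k(x)w(x),\ k(x)|w(x)-w(y)|+w(x)|k(x)-k(y)|\bigr\}.
\]
Thus $\omega_\psi(x,y)\le C|x-y|(\br x^{-5}+\br y^{-5})$, and $\mathcal K_\psi\le C$ by \eqref{eq:Phi}.

\step{Step 2: A pointwise inequality.}
Put $l_i=\xi_i\wedge k_i$, $d_i=k_i-l_i$ and $e_i=\xi_i-l_i$. Then $e_i\psi_i=0$ and $\psi_i=\psi(v_i,l_i)$. With $\Lambda=k_3k_4(w_3+w_4)+k_2w_2$, we claim that
\begin{equation}\label{eq:kruzhkov}
 \bigl(q(\mathbf k)-q(\bx)\bigr)\Delta\psi\le C\sym\bigl[|\xi_1-k_1|\Lambda+(\varepsilon\wedge k_1)w_1k_2+e_2e_3\,\omega_\psi(v_1,v_4)\bigr].
\end{equation}
First, $q(\mathbf k)-q(\mathbf l)=\sum_id_i\,\partial_iq(\mathbf z)$ for some $\mathbf z$ between $\mathbf l$ and $\mathbf k$. Since $w_1+w_2=w_3+w_4$,
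\[
 -w_2-(w_1-\psi_1)\le\Delta\psi\le w_3+w_4,\qquad d_1(w_1-\psi_1)\le2(\varepsilon\wedge k_1)w_1 .
\]
Using $\partial_1q=z_3z_4-z_2(1+z_3+z_4)$, we get $d_1\,\partial_1q\,\Delta\psi\le Cd_1\Lambda+C(\varepsilon\wedge k_1)w_1k_2$.

Next expand $-(q(\mathbf l+\mathbf e)-q(\mathbf l))\Delta\psi$ in powers of $\mathbf e$. Up to relabeling there are four kinds of terms:
\begin{align*}
 -e_1\bigl[l_3l_4-l_2(1+l_3+l_4)\bigr](\psi_2-\psi_3-\psi_4)&\le Ce_1\Lambda,\\
 -e_1e_2(1+l_3+l_4)(\psi_3+\psi_4)&\le0,\\
 e_2e_3(l_1-l_4)(\psi_1-\psi_4)&\le e_2e_3\,\omega_\psi(v_1,v_4),\\
 -e_2e_3e_4\psi_1&\le0 .
\end{align*}
This proves \eqref{eq:kruzhkov}. Dividing it by $\xi_1$ and letting $\xi_1\to\infty$ gives
\begin{equation}\label{eq:kruzhkov2}
 -I_\psi^\infty\le C\bigl[\Lambda+e_3\,\omega_\psi(v_2,v_4)+e_4\,\omega_\psi(v_2,v_3)\bigr].
\end{equation}

\step{Step 3: Integration.}
By \eqref{eq:sigma} and \eqref{eq:Phi}, $\int\Phi\Lambda\,d\sigma_{v_1}\le C\br{v_1}$. So the terms with $\Lambda$ in \eqref{eq:kruzhkov} and \eqref{eq:kruzhkov2} integrate to at most $CX$. By Step~1 and properties (i)--(iii), the terms with $\omega_\psi$, as well as $\int\mathcal K_\psi\,d\rho_t$, are at most $CX^2\le CX$. Since
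\[
 \int\nu[\psi]\,Q(k)\,dv=\frac14\int\Phi\,q(\mathbf k)\,\pi[\Delta\psi]\,d\sigma,
\]
we obtain
\[
 \int\nu[\partial_t\Psi]\,dv-\mathcal Q_t[\psi]\le CX(t)+C\int(\varepsilon\wedge k)\br v^3\,dv .
\]
Insert this in \eqref{eq:ren}, let the time cutoff tend to $\one_{[0,t]}$, and let $\varepsilon\to0$. For almost every $t$,
\[
 Y(t)\le\int w\,(k(0)-f_0)_+\,dv+C\int_0^tX .
\]
By \eqref{eq:XY}, $X(t)\le\|f_0-k(0)\|+C\int_0^tX$. Gronwall's lemma completes the proof.
\end{proof}

\section{Convergence to equilibrium and finite-time condensation}\label{sec:long}

\subsection{Relaxation}

\begin{proposition}[Uniform relaxation]\label{prop:uniform}
For every $\varepsilon>0$ there are $T_\varepsilon$ and $n_\varepsilon$ such that
\[
 S(f^n(t))\ge S(f_\be)-\varepsilon\qquad\text{for all }t\ge T_\varepsilon\text{ and }n\ge n_\varepsilon .
\]
\end{proposition}

\begin{proof}
Suppose not. By \eqref{eq:H} there are then $n_j\to\infty$ with $S(f^{n_j})<S(f_\be)-\varepsilon$ on $[0,j]$. By \eqref{eq:Dint} and Proposition~\ref{prop:moment}, we can choose $t_j\in[0,j]$ so that $g^j=f^{n_j}(t_j)$ satisfies
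\[
 \mathcal M(g^j)\le C,\qquad D_{n_j}(g^j)\to0 .
\]
Put $\phi^j=g^j/(1+g^j)$ and fix $\delta>0$. Where $\theta_{n_j}<1$, one of $g^j_2,g^j_3,g^j_4$ exceeds $n_j$. For each $v_1$, this part of $\Sigma_\delta$ has $\sigma_{v_1}$-measure at most $C_\delta/n_j$. Hence \eqref{eq:D} gives
\begin{equation}\label{eq:small}
 \int_{\Sigma_\delta}(1+g^j_1)\,(\phi^j_1\phi^j_2-\phi^j_3\phi^j_4)^2\,d\sigma\to0 .
\end{equation}
By Lemma~\ref{lem:rigid}, a subsequence of $\phi^j$ converges in $L^1_{\rm loc}$. The limit $\phi$ is nonzero by \eqref{eq:bulk}, and integrable because $\phi^j\le g^j$. Thus
\[
 \phi=e^{-\alpha'-\beta'|v-u|^2},\qquad\alpha'\ge0,\quad\beta'>0,
\]
and $g^j\to g=\phi/(1-\phi)$ locally in measure.

For $i=2,3,4$ we have $\int_{\Sigma_\delta}|\phi^j_i-\phi_i|\,d\sigma_{v_1}\to0$ uniformly in $v_1$. So these three factors may be replaced by their limits in \eqref{eq:small}. Since $\phi_3\phi_4=\phi_1\phi_2$, we find
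\[
 \int_{B_R}(1+g^j)(\phi^j-\phi)^2\,dv\to0\qquad\text{for every }R .
\]
On a compact set where $\phi\le1-\tau$, we have $\phi^j-\phi\ge\tau/2$ wherever $g^j>2/\tau$. The mass of $g^j$ above that level therefore tends to zero, and $g^j\to g$ in $L^1_{\rm loc}(\{\phi<1\})$.

It follows that any weak limit of $g^j\,dv$ has the form $g\,dv+m'\delta_u$ with $m'\ge0$ and $\alpha'm'=0$. Its moments are $(N,0,E)$, since $\mathcal M(g^j)\le C$. Hence $u=0$, and $g=f_\be$ by the uniqueness in \eqref{eq:Fbe}. As $s(g^j)$ is equi-integrable and tight, $S(g^j)\to S(f_\be)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
By \eqref{eq:young} and equi-integrability, $\mathcal S(t)=\lim_nS(f^n(t))$. So $\mathcal S$ is nondecreasing, and its limit is at least $S(f_\be)$ by Proposition~\ref{prop:uniform}.

Let $P=\alpha+\beta|v|^2=s'(f_\be)$. Since $-s''(\xi)=1/(\xi(1+\xi))$,
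\[
 H(v,\xi):=s(f_\be)+P\,(\xi-f_\be)-s(\xi)\ge\frac{(f_\be-\xi)_+^2}{2f_\be(1+f_\be)} .
\]
The conservation laws and $\alpha N_c=0$ give $\int P\,dF_t=\int Pf_\be\,dv$. Therefore
\[
 \int\nu_{t,v}[H]\,dv+\int P\,d\mu_t=S(f_\be)-\mathcal S(t).
\]
The left side is nonnegative, so both sides tend to zero. Put $d_t(v)=\nu_{t,v}[(f_\be-\xi)_+]$. By Cauchy--Schwarz,
\[
 \Bigl(\int|v|^2d_t\,dv\Bigr)^2\le2\bigl(S(f_\be)-\mathcal S(t)\bigr)\int|v|^4f_\be(1+f_\be)\,dv\to0 .
\]
By conservation of energy, the middle expression in \eqref{eq:relax} equals $2\int|v|^2d_t\,dv$. This proves \eqref{eq:relax}.

Thus $F_t\to F_\be$ in total variation outside every ball $B_r$. Conservation of mass then gives $F_t(B_r)\to F_\be(B_r)$ and narrow convergence. If $N_c=0$, then $F_\be(B_r)\to0$ as $r\to0$, and strong convergence follows.
\end{proof}

\subsection{Entropy production at small scales}
From now on $-1<\eta<-1/2$, and
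\[
 p=-\tfrac12-\eta\in(0,\tfrac12).
\]
We write $D_n(f;B)$ for the part of $D_n(f)$ that comes from $v_1\in B$.

\begin{lemma}\label{lem:pairs}
Let $f=f^n(t)$ and $z=f\wedge K$, where $0<K\le\infty$. Let $B=B(u,r)$, with $r\le1/2$ and $B(u,2r)\subset B_n$. For $\lambda\ge10$ and $\delta\ge2/n$,
\[
 \iint_{\substack{v,v'\in B\\|v-v'|>\delta}}(z(v)-\lambda)_+(z(v')-\lambda)_+|v-v'|\,dv\,dv'
 \le Cr^{1+2p}D_n(f;B)+\frac C{\lambda^{1/3}}\Bigl(\int_{B(u,2r)}z\Bigr)^{7/3}.
\]
\end{lemma}

\begin{proof}
Consider the rectangles with $v_1,v_2\in B$, $z_1,z_2\ge\lambda$, $\ell>\delta$, and both sides at least $\ell/2$. By \eqref{eq:sigma}, the integral of $z_1z_2\,d\sigma$ over them is at least the left side. They lie in $B(u,2r)$, and on them $\chi_n=1$ and $\Phi\ge cr^{-1-2p}$.

Suppose first that $z_3\vee z_4<(z_1\wedge z_2)/10$. Then $f_3=z_3$ and $f_4=z_4$. It follows that $\varrho\ge5$ and $G_1+G_2\le(G_3+G_4)/5$. So $\theta_n=1$, and $\mathsf D\ge z_1z_2/2$ by \eqref{eq:D}. These rectangles account for the first term on the right.

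For the others we may assume, at the cost of a factor $4$, that $z_2\le z_1$ and $z_3\ge z_2/10$. Let $\mathfrak m=\int_{B(u,2r)}z$ and $E_i=B(u,2r)\cap\{z\ge2^i\lambda/10\}$, so that $|E_i|\le10\,\mathfrak m/(2^i\lambda)$. Decompose according to $2^i\lambda\le z_2<2^{i+1}\lambda$ and apply Lemma~\ref{lem:radon}. The contribution is at most
\[
 C\mathfrak m\sum_{i\ge0}2^i\lambda\,|E_i|^{4/3}\le C\mathfrak m^{7/3}\lambda^{-1/3}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:morrey}
There is a constant $C_*$ with the following property. For every $K<\infty$, all sufficiently large $n$, all $t$ and all balls,
\[
 \int_{B(u,r)}f^n(t)\wedge K\,dv\le C_*\bigl(1+D_n(f^n(t))\bigr)^{1/2}\,r^p .
\]
\end{proposition}

\begin{proof}
Suppose not. Then for each $j$ there is $K=K_j$ such that the inequality with $C_*=j$ fails for arbitrarily large $n$. We suppress the index $j$ on $K$, $n$, $f=f^n(t)$ and $z=f\wedge K$.

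\step{Step 1: Choice of a scale.}
Choose $B=B(u,r)$ maximizing $r^{-p}\int_Bz$, and put $\mathfrak m=\int_Bz$ and $\lambda=\mathfrak m/r^3$. Then
\begin{equation}\label{eq:max}
 \mathfrak m\ge jr^p,\qquad D_n(f)\le j^{-2}\mathfrak m^2r^{-2p},\qquad \int_{B(u',Rr)}z\le R^p\,\mathfrak m\quad\text{for all }u',R .
\end{equation}
As $\mathfrak m\le C$, we have $r\to0$ and $\lambda\to\infty$ as $j\to\infty$. Also $r^{p-3}\le\lambda\le5K$. So $r$ and $\mathfrak m$ are bounded below in terms of $K$, and by the energy bound $|u|$ is bounded above in terms of $K$. We may therefore take $n$ so large that $nr^3\ge j$ and $|u|\le n/2$.

\step{Step 2: The rescaled densities tend to zero in measure.}
Put $\phi^j(v)=\exp(-\lambda G(u+rv))$. Under this change of variables $\sigma$ is multiplied by $r^7$. On the image of a fixed compact set $\Sigma'\subset\Sigma$ we have $\chi_n=1$ and $\Phi\ge cr^{-1-2p}$ for large $j$. Since $\mathfrak m^2=\lambda^2r^6$, \eqref{eq:max} gives
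\[
 \int_{\Sigma'}\theta_n\,\lambda^{-2}\,\mathsf D\,d\sigma\le Cj^{-2}
\]
in the rescaled variables. The rescaled set $\{f>n\}$ has measure at most $C/(nr^3)$, so $\theta_n\to1$ in measure on $\Sigma'$.

Suppose that $\phi^j_1\phi^j_2-\phi_3^j\phi_4^j\ge\varepsilon$. In the notation of \eqref{eq:D}, $\lambda x\le\log(1/\varepsilon)$ and $\lambda(y-x)\ge\varepsilon$. For large $j$ this gives $f_1,f_2\ge c_\varepsilon\lambda$ and $1-x/y\ge c_\varepsilon$, and hence $\mathsf D\ge c'_\varepsilon\lambda^2$. The same holds with the diagonals exchanged. So Lemma~\ref{lem:rigid} applies to $\phi^j$.

If a subsequence converged to $e^{-P}$, then $\lambda G\to P$ locally in measure. Since $f\ge1/G-1$ and $K/\lambda\ge1/5$, Fatou's lemma and \eqref{eq:max} would give
\[
 \int_{B_R}\frac1P\wedge\frac15\,dv\le R^p\qquad\text{for all }R .
\]
This is impossible, because the left side grows at least linearly in $R$. Hence $\phi^j\to0$. As $f\le1/G$, we conclude that $f(u+r\,\cdot)/\lambda\to0$ locally in measure.

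\step{Step 3: Contradiction.}
By Step~2, $\int_B(z-\Lambda\lambda)_+=(1-o(1))\mathfrak m$ for each fixed $\Lambda\ge1$. Choose $\varepsilon$ with $\varepsilon^p=1/2$. By \eqref{eq:max}, the pairs in $B\times B$ at distance at most $\varepsilon r$ have $z\otimes z$-mass at most $\mathfrak m^2/2$. Lemma~\ref{lem:pairs}, with level $\Lambda\lambda$ and $\delta=\varepsilon r$, now gives
\[
 \bigl(\tfrac12-o(1)\bigr)\varepsilon\,r\mathfrak m^2\le C\bigl(j^{-2}+\Lambda^{-1/3}\bigr)\,r\mathfrak m^2 .
\]
This is false when $\Lambda$ and $j$ are large.
\end{proof}

\subsection{Relaxation implies condensation}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
Let $D(t)=\liminf_nD_n(f^n(t))$. It is integrable on $(0,\infty)$, by \eqref{eq:Dint} and Fatou's lemma. In Proposition~\ref{prop:morrey}, let $n\to\infty$ using \eqref{eq:young}, and then let $K\to\infty$. This gives
\begin{equation}\label{eq:morrey}
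 \int_{B_r}f_t\,dv\le C_*(1+D(t))^{1/2}r^p\qquad\text{for all }r>0 .
\end{equation}

Next fix $r\le1/2$. Cover $B_1$ by finitely many balls $B(u_i,r/2)$ such that the balls $B(u_i,r)$ have bounded overlap. Apply Lemma~\ref{lem:pairs} to each $B(u_i,r)$, with $K=\infty$, $\delta=r/4$ and $\lambda=M$. Sum over $i$ and integrate over $[0,T]$. Letting $n\to\infty$, then $M\to\infty$, then $T\to\infty$, we obtain from \eqref{eq:Dint}
\[
 \int_0^\infty\rho_t\bigl(\{v\in B_1,\ r/4<|v-v'|\le r/2\}\bigr)\,dt\le Cr^{2p}.
\]
Summing over dyadic $r$ shows that $Z(t)=\rho_t(\{v,v'\in B_{1/8},\ v\ne v'\})$ is integrable.

Choose $T_i$ with $\int_{T_i}^\infty(D+Z)\le4^{-i}$, and let
\[
 \mathcal N=\bigcup_{i\ge1}\{t\ge T_i:D(t)+Z(t)>2^{-i}\}.
\]
This set has measure at most $1$, and $D+Z\to0$ outside it. All remaining limits are taken outside $\mathcal N$.

By \eqref{eq:relax} and \eqref{eq:morrey}, $\|f_t-f_\be\|\to0$. Conservation of mass gives $m(t)\to N_c$. The total mass of $\rho_t$ is $m(t)^2$, and its mass outside $B_{1/8}\times B_{1/8}$ is at most $128\,m(t)\|\mu_t\|^\circ\to0$. Hence $\rho_t(\{v\ne v'\})\to0$ and $\rho_t(\{v=v'\})\to N_c^2$.

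Finally, let $f_0$ be even. Then each $f^n(t)$ is even by uniqueness, so $\rho_t$ is invariant under $(v,v')\mapsto(v,-v')$. Thus
\[
 \rho_t(\{v=v'\ne0\})=\rho_t(\{v=-v'\ne0\})\to0 .
\]
It follows that
\[
 m(t)^2\ge m(t)\,\mu_t(\{0\})\ge\rho_t(\{(0,0)\})\to N_c^2 .
\]
So $F_t(\{0\})=\mu_t(\{0\})\to N_c$ and $\|\mu_t-N_c\delta_0\|\to0$. Together with $\|f_t-f_\be\|\to0$, this gives $\|F_t-F_\be\|\to0$.
\end{proof}

\begin{thebibliography}{EMV03}

\bibitem[AV02]{AV} R. Alexandre and C. Villani, \emph{On the Boltzmann equation for long-range interactions}, Comm. Pure Appl. Math. \textbf{55} (2002).

\bibitem[BDS11]{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi, \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. \textbf{305} (2011).

\bibitem[BE16]{BE} M. Briant and A. Einav, \emph{On the Cauchy problem for the homogeneous Boltzmann--Nordheim equation for bosons: local existence, uniqueness and creation of moments}, J. Stat. Phys. \textbf{163} (2016); arXiv:1310.7220.

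\bibitem[CL19]{CL19} S. Cai and X. Lu, \emph{The spatially homogeneous Boltzmann equation for Bose--Einstein particles: rate of strong convergence to equilibrium}, J. Stat. Phys. \textbf{175} (2019).

\bibitem[CL26]{CL26} S. Cai and X. Lu, \emph{Convergence and non-convergence to Bose--Einstein condensation}, J. Math. Phys. \textbf{67} (2026); arXiv:2501.10073.

\bibitem[DB74]{DB} G. Di Blasio, \emph{Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case}, Comm. Math. Phys. \textbf{38} (1974).

\bibitem[DL89]{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. \textbf{130} (1989).

\bibitem[DM87]{DM} R. J. DiPerna and A. J. Majda, \emph{Oscillations and concentrations in weak solutions of the incompressible fluid equations}, Comm. Math. Phys. \textbf{108} (1987).

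\bibitem[EMV03]{EMV} M. Escobedo, S. Mischler and M. A. Valle, \emph{Homogeneous Boltzmann equation in quantum relativistic kinetic theory}, Electron. J. Differential Equations, Monograph 4 (2003).

\bibitem[EV14]{EV14} M. Escobedo and J. J. L. Vel\'azquez, \emph{On the blow up and condensation of supercritical solutions of the Nordheim equation for bosons}, Comm. Math. Phys. \textbf{330} (2014).

\bibitem[EV15]{EV15} M. Escobedo and J. J. L. Vel\'azquez, \emph{Finite time blow-up and condensation for the bosonic Nordheim equation}, Invent. Math. \textbf{200} (2015).

\bibitem[Kru70]{Kr} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Math. USSR-Sb. \textbf{10} (1970).

\bibitem[LL19]{LiLu} W. Li and X. Lu, \emph{Global existence of solutions of the Boltzmann equation for Bose--Einstein particles with anisotropic initial data}, J. Funct. Anal. \textbf{276} (2019); arXiv:1706.06235.

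\bibitem[Lio94]{Lions} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications, I, II}, J. Math. Kyoto Univ. \textbf{34} (1994).

\bibitem[Lu99]{Lu99} X. Lu, \emph{Conservation of energy, entropy identity, and local stability for the spatially homogeneous Boltzmann equation}, J. Stat. Phys. \textbf{96} (1999).

\bibitem[Lu04]{Lu04} X. Lu, \emph{On isotropic distributional solutions to the Boltzmann equation for Bose--Einstein particles}, J. Stat. Phys. \textbf{116} (2004).

\bibitem[Lu05]{Lu05} X. Lu, \emph{The Boltzmann equation for Bose--Einstein particles: velocity concentration and convergence to equilibrium}, J. Stat. Phys. \textbf{119} (2005).

\bibitem[Lu13]{Lu13} X. Lu, \emph{The Boltzmann equation for Bose--Einstein particles: condensation in finite time}, J. Stat. Phys. \textbf{150} (2013).

\bibitem[LL26]{LL26} S. Luo and J.-G. Liu, \emph{Bose--Einstein condensation without an initial low-energy concentration assumption}, arXiv:2609.01436 (2026).

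\bibitem[MW99]{MW} S. Mischler and B. Wennberg, \emph{On the spatially homogeneous Boltzmann equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{16} (1999).

\bibitem[Nor28]{Nor} L. W. Nordheim, \emph{On the kinetic method in the new statistics and its application in the electron theory of conductivity}, Proc. Roy. Soc. London A \textbf{119} (1928).

\bibitem[OW22]{OW} Z. Ouyang and L. Wu, \emph{On the quantum Boltzmann equation near Maxwellian and vacuum}, J. Differential Equations \textbf{316} (2022).

\bibitem[ST95]{ST} D. V. Semikoz and I. I. Tkachev, \emph{Kinetics of Bose condensation}, Phys. Rev. Lett. \textbf{74} (1995).

\bibitem[Spo10]{Spohn} H. Spohn, \emph{Kinetics of the Bose--Einstein condensation}, Phys. D \textbf{239} (2010).

\bibitem[UU33]{UU} E. A. Uehling and G. E. Uhlenbeck, \emph{Transport phenomena in Einstein--Bose and Fermi--Dirac gases. I}, Phys. Rev. \textbf{43} (1933).

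\bibitem[Vil02]{Vil} C. Villani, \emph{A review of mathematical topics in collisional kinetic theory}, Handbook of Mathematical Fluid Dynamics, Vol.~I, North-Holland, 2002.

\bibitem[Zho23]{Zhou} Y.-L. Zhou, \emph{Global well-posedness of the quantum Boltzmann equation for bosons interacting via inverse power law potentials}, Adv. Math. \textbf{430} (2023).

\end{thebibliography}
\end{document}
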